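# Destabilization and Minimal Euler Characteristics for Manifolds with Finite Fundamental Group

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a finite group $G$, let $q_{2n}(G)$ be the least value of $(-1)^n\chi(M)$ among closed oriented topological $2n$-manifolds with fundamental group $G$ and $(n-1)$-connected universal cover. The bounds of Adem and Hambleton for this invariant can be arbitrarily far apart. We determine it up to an additive error of at most $2$. In dimension four the error is at most $1$, and this is optimal. The estimate comes from an exact formula, proved by a local-global principle for splitting off connected summands. As applications we characterize the finite solvable fundamental groups of rational homology $4$-spheres and compute $q_4$ for all finite abelian groups.

## 1. Introduction

How small can the Euler characteristic of a closed even-dimensional manifold be, once a finite fundamental group has been prescribed? Throughout, $G$ is a non-trivial finite group, $n\ge2$ and $\varepsilon=(-1)^n$. Let $\mathcal M_{2n}(G)$ be the class of closed, connected, oriented topological $2n$-manifolds $M$ with $(n-1)$-connected universal cover and a given isomorphism $\pi_1(M)\cong G$. The invariant
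$$q_{2n}(G)=\min\{\varepsilon\chi(M): M\in\mathcal M_{2n}(G)\}$$
is due to Hausmann and Weinberger [HW] for $n=2$, and to Adem and Hambleton [AH] in general. The best general estimate known to us is [AH, Theorem A]:
$$\max\{e_n(G),\ \mu'_n(G)-\mu'_{n-1}(G)\}\le q_{2n}(G)\le 2\mu_n(G).\tag{1}$$
Here $\mu_k$ and $\mu_k'$ are Swan's invariants of free and projective resolutions [Sw], and $e_n$ is computed from the Betti numbers of $G$ over prime fields.

We also use the class $\sigma(M)=c_*[M]\in H_{2n}(G;\mathbb Z)$, where $c\colon M\to BG$ is the classifying map. Let $R_{2n}(G)$ be the set of all these classes. It equals $H_{2n}(G;\mathbb Z)$ if $n=2$, or if all prime divisors of $|G|$ exceed $n$ (Lemma 2.4).

A *simple module* $V$ means a simple $\mathbb F_pG$-module, for any prime $p$. Dimensions, duals and ranks are taken over the finite field $F=\operatorname{End}_G(V)$.

**Definition 1.1.** Put $\eta_k(V)=\sum_{i=0}^k(-1)^{k-i}\dim H^i(G;V)$. For $\sigma\in H_{2n}(G;\mathbb Z)$, let $\rho_\sigma(V)$ be the rank of the pairing
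$$H^n(G;V)\times H^n(G;V^*)\to F,\qquad (x,y)\mapsto\langle x\cup y,\sigma\rangle,$$
and set
$$\nu_\sigma(V)=\eta_n(V)+\eta_n(V^*)-\rho_\sigma(V),\qquad \nu_n(G)=\min_{\sigma\in R_{2n}(G)}\ \max_V\left\lceil\frac{\nu_\sigma(V)}{\dim V}\right\rceil .$$

**Theorem A.** *For every non-trivial finite group $G$ and every $n\ge2$,*
$$\nu_n(G)\le q_{2n}(G)\le\nu_n(G)+2.$$
*If $n=2,4$ or $8$, then $q_{2n}(G)\le\nu_n(G)+1$.*

The number $\nu_n(G)$ is at least the lower bound in (1). For $n=2$ both possible values occur (§6).

**Example 1.2.** For $G=(\mathbb Z/p)^k$ and $k\to\infty$, the two sides of (1) differ asymptotically by a factor of $2$. Theorem A gives $q_{2n}(G)=k^n/n!+O(k^{n-1})$ for every $p$ and $n$.

The remaining error can be identified. With coefficients in $V$, the equivariant intersection form of $M$ becomes a form over a finite field. An integer $\delta_V(M)\in\{0,\dots,4\}$ measures its failure to be hyperbolic (Definition 3.2). We put $\operatorname{sign}M=0$ for $n$ odd.

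**Theorem B.** *For $M\in\mathcal M_{2n}(G)$, let $\bar q(M)$ be the least integer $d\equiv\chi(M)\pmod 2$ such that*
$$d\ge2+|\operatorname{sign}M|\qquad\text{and}\qquad d\dim V\ge\nu_{\sigma(M)}(V)+\delta_V(M)\ \text{ for all simple }V.$$
*If $\varepsilon\chi(M)\ge2$, then $M\approx M'\#P$, where $P$ is $(n-1)$-connected with hyperbolic intersection form and $\varepsilon\chi(M')=\bar q(M)$. Moreover,*
$$\max\{2,q_{2n}(G)\}=\min_M\bar q(M).$$

**Remark 1.3.** The number $\bar q(M)$ is unchanged by adding copies of $S^n\times S^n$. By [Kr], it therefore depends only on a bordism class over the normal $(n-1)$-type. For $n$ even we have $q_{2n}(G)\ge2$, so the formula gives $q_{2n}(G)$ exactly. For $n$ odd, $q_{2n}(G)$ is even and non-negative, and the formula fails only to distinguish $0$ from $2$.

In dimension four we evaluate the $\delta_V$. For solvable $G$, Theorem 5.6 lists all triples $(\sigma,\chi,\operatorname{sign})$ that occur, in terms of cohomology operations. This gives $q_4(G)$ explicitly and solves the topological geography problem of [KL2] for these groups. A special case answers, for solvable groups, the question in [AH, §1] about rational homology spheres. Orthogonal modules, the forms $Q_\sigma$ and admissible pairs are defined in §5.

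**Theorem C.** *A finite solvable group $G$ is the fundamental group of a topological rational homology $4$-sphere if and only if some $\sigma\in H_4(G;\mathbb Z)$ satisfies the following conditions.*

1. *$\nu_\sigma(V)\le2\dim V$ for all simple $V$.*
2. *If equality holds and $V$ is orthogonal, then the quadratic form $Q_\sigma$ on $H^2(G;V)$ has a hyperbolic subspace of dimension $\rho_\sigma(V)$.*
3. *The pair $(\sigma,0)$ is admissible.*

*If $|G|$ is odd, the first condition implies the other two.*

For finite abelian groups of rank at least $7$, Kirk and Livingston [KL1, Theorem 2] found $q_4$ up to an error of at most $2$.

**Theorem D.** *Let $G$ be a finite abelian group minimally generated by $k\ge3$ elements. Then $q_4(G)=1+\binom{k-1}2$, unless $k\equiv1,2\pmod4$ and $G/2G$ has rank $k$. In that case $q_4(G)=2+\binom{k-1}2$.*

Several ingredients have precedents. The class $\sigma(M)$ was used to describe $\pi_n(M)$ in [HK1] and [AH], and lower bounds from its pairing with trivial coefficients appear in [KL2]. Hambleton and Kreck [HK2] proved cancellation theorems for hyperbolic summands over $\mathbb ZG$. Those concern uniqueness, whereas we need existence, which we obtain by adapting the classical spinor genus method of Eichler and Kneser. Our treatment of spin universal covers is modelled on Teichner [Te], and the building blocks for Theorem D come from [KL1].

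Section 2 contains the lower bound. Section 3 reduces splitting to algebra over finite fields, and Section 4 proves Theorems A and B. Section 5 treats dimension four. Section 6 contains the proof of Theorem D, examples and questions. The local-global principle is proved in Appendix A.

## 2. Fundamental classes and the lower bound

Fix $M\in\mathcal M_{2n}(G)$ and write $\sigma=\sigma(M)$ and $\Lambda=\mathbb ZG$. The right $\Lambda$-module $\pi=\pi_n(M)=H_n(\widetilde M)$ carries the intersection form $\lambda$, with
$$\lambda(xa,yb)=\bar a\lambda(x,y)b,\qquad \lambda(y,x)=\varepsilon\overline{\lambda(x,y)}.$$
Let $m_V=m_V(M)$ be the rank of the pairing $(x\otimes f,y\otimes v)\mapsto f(\lambda(x,y)v)$ between $\pi\otimes_\Lambda V^*$ and $\pi\otimes_\Lambda V$.

**Proposition 2.1.** $m_V(M)=\varepsilon\chi(M)\dim V-\nu_\sigma(V)$.

*Proof.* The map $H^i(G;V)\to H^i(M;V)$ is bijective for $i<n$ and injective for $i=n$. Let $A(V)$ be its image in degree $n$, and let $r=\dim H^n(M;V)$. Poincaré duality gives
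$$\varepsilon\chi(M)\dim V=r-\eta_{n-1}(V)-\eta_{n-1}(V^*).$$
Let $I(V)\subset H^n(M;V)\cong H_n(M;V)$ be the image of $\pi\otimes V$. The Hopf sequence $\pi\otimes V\to H_n(M;V)\to H_n(G;V)\to0$ shows that $I(V)=A(V^*)^\perp$ for the cup product pairing.

Now $m_V$ is the rank of this pairing on $I(V)\times I(V^*)$. Its kernel in $I(V)$ is $I(V)\cap A(V)$, of dimension $\dim H^n(G;V)-\rho_\sigma(V)$. Hence
$$m_V=r-\dim H^n(G;V^*)-\dim H^n(G;V)+\rho_\sigma(V).$$
The result follows since $\dim H^n=\eta_n+\eta_{n-1}$. ∎

**Corollary 2.2.** $\max\{e_n(G),\mu'_n(G)-\mu'_{n-1}(G)\}\le\nu_n(G)\le q_{2n}(G)$.

*Proof.* The second inequality holds because $m_V\ge0$. For the first, $\rho_\sigma(V)\le\dim H^n(G;V^*)$ gives $\nu_\sigma(V)\ge\eta_n(V)-\eta_{n-1}(V^*)$. For $V=\mathbb F_p$ these are the numbers defining $e_n(G)$. For general $V$, use Swan's formula $\mu'_k(G)=\max_V\lceil\eta_k(V)/\dim V\rceil$ (see [Sw] and [AH, §2]). ∎

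If $p\nmid|G|$, then $\nu_\sigma(\mathbb F_p)=2\varepsilon$, and $\nu_\sigma(V)=0$ for non-trivial $V$. Thus $\nu_n(G)\ge0$, and $\nu_n(G)\ge2$ for $n$ even.

**Remark 2.3.** For $n$ even, let $Y=H_n(M;\mathbb Z)/\text{torsion}$ and let $h\colon\pi\to Y$ be the Hurewicz map. Then $\nu_\sigma(\mathbb F_p)-2=\operatorname{rank}Y-m_{\mathbb F_p}\ge0$. Equality holds exactly when $h$ is onto modulo $p$.

**Lemma 2.4.** *The set $R_{2n}(G)$ contains every class represented by a stably framed manifold. It equals $H_{2n}(G;\mathbb Z)$ if $n=2$, or if every prime divisor of $|G|$ exceeds $n$.*

*Proof.* The first statement is surgery below the middle dimension. For $n=2$, every class is represented by a smooth oriented $4$-manifold, and surgery on circles corrects the fundamental group. For $p>n$, the stable stems have no $p$-torsion in degrees below $2p-3\ge2n-1$. The Atiyah–Hirzebruch spectral sequence then shows that reduced framed bordism maps onto $H_{2n}(G;\mathbb Z)$. ∎

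## 3. Quadratic modules and connected sums

Counting double points defines the reduced self-intersection number
$$\tilde\mu\colon\pi\to\Lambda/(\mathbb Z+\{a-\varepsilon\bar a\}),\qquad \lambda(x,x)\equiv\tilde\mu(x)+\varepsilon\overline{\tilde\mu(x)}\pmod{\mathbb Z}.$$
See [Wa, Chapter 5], and [KS], [FQ], [PRT] for the topological category. We define a submodule $L\subset\pi$ and a map $\mu\colon L\to\Lambda/\Delta$ as follows.

- For $n$ odd, take $L=\pi$, $\Delta=\mathbb Z+\{a+\bar a\}$ and $\mu=\tilde\mu$.
- For $n$ even, take $L=\{x: h(x)\cdot h(x)\text{ is even}\}$ and $\Delta=\{a-\bar a\}$. Let $\mu(x)$ be the unique class with $\mu(x)+\overline{\mu(x)}=\lambda(x,x)$.

In both cases
$$\mu(x+y)=\mu(x)+\mu(y)+\lambda(x,y),\quad \mu(xa)=\bar a\mu(x)a,\quad \lambda(x,x)=\mu(x)+\varepsilon\overline{\mu(x)}.$$
We call $M$ *even* if $L=\pi$, and *odd* otherwise. In the odd case $L$ has index $2$ and $\widetilde M$ has an odd intersection form, so $n=2,4$ or $8$ by the Hopf invariant one theorem. A *hyperbolic pair* consists of $x,y\in L$ with $\mu(x)=\mu(y)=0$ and $\lambda(x,y)=1$.

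**Lemma 3.1.** *If $L$ contains a hyperbolic pair, then $M\approx M'\#P$, where $M'\in\mathcal M_{2n}(G)$ and $P$ is $(n-1)$-connected with hyperbolic intersection form of rank $2$.*

*Proof.* For $n=2$ this holds with $P=S^2\times S^2$, by Freedman's hyperbolic embedding theorem [PRT, §2], since finite groups are good.

For $n\ge3$, remove the interior of a ball $D$ to obtain $M_0$. Represent $x,y\in\pi\cong\pi_n(M_0,\partial D)$ by immersed handles
$$(D^n\times D^n,\,S^{n-1}\times D^n)\to(M_0,\partial D)$$
with cores in general position. No normal bundle condition arises, since the cores are discs. Each intersection or double point has a label in $G$.

The points with label $g\ne1$ cancel algebraically, and the Whitney trick removes them. The points with label $1$ can be piped off the boundary, as in the proof of the $\pi$–$\pi$ theorem [Wa, Chapter 4]. These operations are available topologically by [KS].

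The union of $D$ and the resulting embedded handles has a hyperbolic intersection form. Its boundary is therefore a simply connected homology sphere, hence is homeomorphic to $S^{2n-1}$. Split $M$ along this sphere. ∎

Now let $\Lambda_p=\mathbb Z_pG$, with radical $J$, and let $L_p=L\otimes\mathbb Z_p$. The involution permutes the factors of $\Lambda_p/J=\prod_V\operatorname{End}_F(V)$. The quadratic module $L_p/L_pJ$ splits orthogonally according to the orbits. Hermitian Morita theory [HO, Chapter 8] converts the piece belonging to $V$ into one of the following.

**(i)** If the factor of $V$ is moved, we obtain the pairing of $L\otimes V^*$ with $L\otimes V$, of rank $m_V$. Put $i_V=\lfloor m_V/2\rfloor$.

**(ii)** Otherwise $V$ has a non-singular invariant form $b$, and $L\otimes V$ carries the form $b(v,\lambda(x,y)v')$. This form is hermitian or alternating, or else it is the polar form of the quadratic form determined by
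$$q(x\otimes v)=b(v,\mu(x)v).$$
The quadratic case occurs when $b$ is $F$-bilinear and one of the following holds:

- $p$ is odd and $b$ is $\varepsilon$-symmetric;
- $p=2$ and $(V,\varepsilon)\ne(\mathbb F_2,-1)$.

In characteristic $2$, a bilinear $b$ is alternating unless $V=\mathbb F_2$. Let $i_V$ be the largest number of mutually orthogonal hyperbolic planes in the possibly degenerate space $L\otimes V$.

In both cases, the piece belonging to $V$ contains a hyperbolic pair over the corresponding factor ring if and only if $i_V\ge\dim V$.

**Definition 3.2.** $\delta_V(M)=m_V-2i_V$.

**Lemma 3.3.** *We have $0\le\delta_V\le m_V$ and $\delta_V\equiv m_V\pmod2$. If $M$ is even or $V\ne\mathbb F_2$, then $\delta_V\le2$, and $\delta_V\le1$ outside the quadratic case. Adding an $(n-1)$-connected summand with hyperbolic form does not change $\delta_V$.*

*Proof.* If $M$ is even or $V\ne\mathbb F_2$, then $L\otimes V\to\pi\otimes V$ is onto, so the form has rank $m_V$. Over a finite field, an anisotropic space has dimension at most $2$ in the quadratic case, at most $1$ in the hermitian case, and $0$ in the alternating case. The last statement follows from Witt cancellation. ∎

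For $n$ even and $V=\mathbb F_2$, consider the $\mathbb Z/4$-valued form $\phi(x)=h(x)\cdot h(x)$ on $\pi\otimes_\Lambda\mathbb F_2$. The image of $L$ is the subspace where $\phi$ is even, and there $\phi=2q$. So $i_{\mathbb F_2}$ counts hyperbolic planes in $\phi$.

Non-singular $\mathbb Z/4$-valued forms are classified by dimension, parity and the Brown invariant $\beta\in\mathbb Z/8$ [Br], [Wo]. The invariant $\beta$ is additive and congruent to the dimension modulo $2$. For the reduction of a unimodular lattice it equals the signature modulo $8$.

**Lemma 3.4.** *Let $K$ be a complement to the radical of $\phi$. Then $\delta_{\mathbb F_2}(M)$ is at most the entry in the following table.*

| $\pm\beta(K)$ | 0 | 1 | 2 | 3 | 4 |
|---|---|---|---|---|---|
| $M$ even | 0 | – | – | – | 2 |
| $M$ odd | 2 | 1 | 2 | 3 | 4 |

*Equality holds if $\phi$ vanishes on the radical. Otherwise $K$ can be chosen with $\beta(K)\in\{0,1\}$.*

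*Proof.* The entry is the least dimension of a form with the given parity and Brown invariant. The classification gives the first two statements. If $\phi(z)=2$ for some $z$ in the radical, then adding $z$ to vectors in an orthonormal or symplectic basis of $K$ changes their values by $2$ at will. ∎

**Lemma 3.5.** *If $i_V\ge\dim V$ for all simple $V$ of characteristic $p$, then $L_p$ contains a hyperbolic pair.*

*Proof.* Lift a hyperbolic pair from $L_p/L_pJ$ to $x,y\in L_p$. Multiply $y$ by a unit so that $\lambda(x,y)=1$. If $\mu(x)$ is represented by $a\in J^k$, then $\mu(x-ya)=\bar a\mu(y)a$ is represented in $J^{2k}$. Renormalize $y$ and repeat. In the limit, $\mu(x)=0$ and $\lambda(x,y)=1$. Finally replace $y$ by $y-\varepsilon x\mu(y)$. ∎

The following local-global principle is proved in Appendix A.

**Theorem 3.6.** *Suppose that $\varepsilon\chi(M)\ge4+|\operatorname{sign}M|$, and that $L_p$ contains a hyperbolic pair for every prime $p$. Then $L$ contains a hyperbolic pair.*

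## 4. The proofs of Theorems A and B

*The proof of Theorem B.* If $\varepsilon\chi(M)\ge2$, then $d=\varepsilon\chi(M)$ satisfies the stated inequalities, because $\delta_V\le m_V$. Suppose that $d=\varepsilon\chi(M)-2$ also satisfies them. By Proposition 2.1,
$$2i_V=\varepsilon\chi(M)\dim V-\nu_\sigma(V)-\delta_V\ge2\dim V\quad\text{for all }V.$$
Lemma 3.5, Theorem 3.6 and Lemma 3.1 now split off a summand, lowering $\varepsilon\chi$ by $2$. The class $\sigma$, the signature and the $\delta_V$ are unchanged. We repeat this until $\varepsilon\chi=\bar q(M)$.

After stabilizing if necessary, it follows that $\bar q(M)\ge\max\{2,q_{2n}(G)\}$ for every $M$. Equality holds for a manifold realizing $q_{2n}(G)$, stabilized once if $q_{2n}(G)=0$. ∎

We shall use the following consequence of Lemma 3.3 several times.

$(*)$ *Suppose that $M$ is even or $V\neq\mathbb F_2$. If $d\equiv\chi(M)\pmod 2$ and $d\dim V>\nu_\sigma(V)$, then $d\dim V\ge\nu_\sigma(V)+\delta_V$.*

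Indeed, $d\dim V-\nu_\sigma(V)$ is positive and has the parity of $\delta_V\le2$.

*The proof of Theorem A.* The lower bound is Corollary 2.2. Choose $M$ so that $\sigma=\sigma(M)$ attains the minimum $\nu=\nu_n(G)$. For $n$ even, put $t=\nu_\sigma(\mathbb F_2)-2\ge0$.

First let $n\ne2,4,8$, so that $M$ is even. Choose $d\in\{\nu+1,\nu+2\}$ with $d\equiv\chi(M)\pmod2$. By $(*)$ and Theorem B, it suffices to arrange that $d\ge2+|\operatorname{sign}M|$. For $n$ odd this is automatic.

For $n$ even, add copies of Milnor's $E_8$-manifold, with either orientation, so that $|\operatorname{sign}M|\le4$. Since $M$ is even, $m_{\mathbb F_2}$ is even and $d\equiv t\pmod 2$. As $d>t+2$, we get $d\ge t+4$. There are three cases.

- If $d\ge6$, we are done.
- If $d=5$, the signature is odd, so its absolute value is at most $3$.
- If $d=4$, then $t=0$. By Remark 2.3 the lattice $Y$ is even, so the signature is divisible by $8$ and hence zero.

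Now let $n=2,4$ or $8$. Put $d=\nu+1$ and $e=d-2-t\ge1$. Choose $j$ with $|j|\le4$ and $j\equiv\operatorname{sign}M-\beta(K)\pmod8$, where $K$ is as in Lemma 3.4. Then $j\equiv t\pmod2$. If $t=0$, then $K\cong Y/2Y$ and $j=0$. So $|j|\le t+2$ in all cases.

Choose $\beta'\in\{0,\pm1\}$ with $\beta'\equiv e\pmod2$ and $\beta'j\le0$. Then $|j+\beta'|\le t+e=d-2$.

Adding a complex, quaternionic or octonionic projective plane changes $\operatorname{sign}M$ and $\beta(K)$ by the same amount $\pm1$. We may therefore arrange that $M$ is odd, $\operatorname{sign}M=j+\beta'$ and $\beta(K)=\beta'$. Now $\chi(M)\equiv d\pmod2$, and Lemma 3.4 gives $\delta_{\mathbb F_2}\le e$. The other modules are covered by $(*)$. Hence $\bar q(M)\le d$. ∎

## 5. Four-manifolds and rational homology spheres

In this section $n=2$, and $N$ denotes a closed oriented $4$-manifold with a map $c\colon N\to BG$.

**§5A. Pontryagin squares.** Let $A$ be a $G$-module and $Q\colon A\to C$ an invariant quadratic function with polar form $b$. The group $H^4(K(A,2);C)$ consists of the quadratic functions $A\to C$. A *Pontryagin square* for $Q$ is a class in $H^4(K(A,2)_{hG},BG;C)$ which restricts to $Q$ on the fibre.

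Evaluation on $[N]$ and on $\sigma$ gives functions $Q_N$ on $H^2(N;A)$ and $Q_\sigma$ on $H^2(G;A)$. Their polar forms are the cup products defined by $b$. We need the following instances.

1. For $A=\mathbb F_2$ and $a\mapsto a^2\in\mathbb Z/4$, we have the classical square, written $\mathcal P$.
2. For $u\in H^1(G;\mathbb F_2)=\operatorname{Hom}(G,\pm1)$, let $A_u$ be $\mathbb Z/4$ with $G$ acting through $u$, and let $Q(a)=a^2\in\mathbb Z/8$. Use the classical formula $x\cup x+x\cup_1\delta x$ on cochains with coefficients in the sign module $\mathbb Z_u$.
3. Let $A'_u=\mathbb F_2^2$, with $G$ interchanging the coordinates through $u$, and let $Q'(a,a')=aa'$. Use the Evens norm.
4. Let $V$ be simple with a non-singular invariant symmetric $F$-bilinear form $b$, and let $p$ be odd. Take $Q(v)=\frac12b(v,v)$ and half the cup square.
5. Let $V\ne\mathbb F_2$ be simple with such a form, and let $p=2$. Suppose that the image $\bar G$ of $G$ in $GL(V)$ has a non-trivial elementary abelian normal subgroup $O$.

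In case 5, $O$ has odd order and $V^O=0$. Averaging gives a unique $O$-invariant quadratic form $Q$ with polar form $b$, and uniqueness makes it $G$-invariant. The groups $H^i(K(V,2);F)$ for $i=2,3$ have no $O$-invariants. By the Serre spectral sequence, $Q$ therefore has a unique Pontryagin square over $\bar G$.

The same argument applies to non-simple modules with $V^O=0$. By uniqueness these squares are compatible with module maps, restriction and transfer. In particular $Q_N$ is a quadratic form over $F$.

We call the modules in cases 4 and 5 *orthogonal*. A non-trivial simple module in characteristic $2$ which has a non-singular invariant $F$-bilinear form, but does not fall under case 5, is called *wild*. Solvable groups have no wild modules.

**Lemma 5.1.** *Let $N\in\mathcal M_4(G)$ and $x\in\pi$, and write $\lambda(x,x)=k+a+\bar a$ with $k\in\mathbb Z$. Then $Q_N(x\otimes v)=kQ(v)+b(v,av)$ for $v\in A$. The classes $x\otimes v$ are orthogonal to $c^*H^2(G;A)$.*

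*Proof.* Identify $\pi$ with $H^2(N;\Lambda)$, and pull the square back along $\Lambda\to A$, $1\mapsto v$. Since $\operatorname{Hom}(\Lambda,C)$ is coinduced, every invariant quadratic function on $\Lambda$ has a unique Pontryagin square.

The universal such function takes values in $\Gamma(\Lambda)_G$, where $\Gamma$ is Whitehead's functor. This group is free abelian and embeds in $(\Lambda\otimes\Lambda)_G=\Lambda$, with image $\mathbb Z+\{a+\bar a\}$. Under this embedding the universal square becomes the cup square, whose value is $\lambda(x,x)$. This gives the formula. Orthogonality holds because $c$ vanishes on spherical classes. ∎

**Lemma 5.2.** *If $V$ is orthogonal, the non-singular form $Q_N$ has Witt class $\operatorname{sign}(N)\,[V]$.*

*Proof.* We allow non-simple modules of the same kinds. The difference $\omega=[Q_N]-\operatorname{sign}(N)[V]$ is a bordism invariant and vanishes for simply connected $N$. So it is a homomorphism from $H_4(G;\mathbb Z)$ to the Witt group of $F$, which is a $2$-group. To prove $\omega=0$ we may make three kinds of reduction.

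- We may replace $G$ by a subgroup of odd index, or by its image in $GL(V)$.
- If $G$ permutes the summands of an orthogonal decomposition, we may pass to the individual summands and their stabilizers, by Shapiro's lemma.
- If $U$ is a totally singular submodule, we may replace $V$ by $U^\perp/U$. Indeed, $V\perp-(U^\perp/U)$ has an invariant Lagrangian. By exactness and duality, the image of its cohomology is a Lagrangian in $H^2$.

Let $p$ be odd, and take $G$ to be a $2$-group. By [CF], it permutes an orthogonal decomposition into subspaces of dimension at most $2$. We may thus assume that $\dim V\le2$ and that $G$ is a Sylow $2$-subgroup of $O(V)$. Then $G$ has order $2$, or is a four-group, or is dihedral.

In the dihedral case, $H_4(G;\mathbb Z)\cong(\mathbb Z/2)^2$ is generated by classes from the two types of four-subgroup. To see this, write $H^*(G;\mathbb F_2)=\mathbb F_2[x,y,w]/(xy)$, and note that $x^2w$ and $y^2w$ detect maps of $\mathbb{RP}^3\times S^1$ through these subgroups. For a four-group, $V$ is an orthogonal sum of invariant lines. Since $H_4(\mathbb Z/2;\mathbb Z)=0$, we get $\omega=0$.

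Let $p=2$. Take $G=O\rtimes S$, with $S$ a $2$-group. The module $V$ is the orthogonal sum of the spaces $V^{O'}$, for $O'$ of prime index in $O$. So we may assume that $O$ has prime order.

A minimal submodule is either non-singular or totally isotropic. In the second case $Q$ is additive and invariant on it, hence zero. We may therefore assume that $V$ is simple. The normal $2$-subgroup $C_S(O)$ then acts trivially. The quotient has cyclic Sylow $2$-subgroups, so its $H_4$ has no $2$-torsion. ∎

When $Q_\sigma$ or $\mathcal P_\sigma$ vanishes on its radical, we write $[Q_\sigma]$ or $\beta(\mathcal P_\sigma)$ for the invariant of the non-singular quotient.

**Lemma 5.3.** *Let $M\in\mathcal M_4(G)$ have class $\sigma$ and signature $s$.*

1. *For orthogonal $V$, we have $\delta_V=0$ if and only if $Q_\sigma$ is non-zero on its radical or $[Q_\sigma]=s[V]$.*
2. *The form $\phi$ vanishes on its radical if and only if $\mathcal P_\sigma$ does. In that case $\beta(K)=s-\beta(\mathcal P_\sigma)$.*

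*Proof.* Let $A$ and $I=A^\perp$ be the subspaces of $H^2(M;V)$ from Proposition 2.1, and let $R=A\cap I$ be their common radical. By Lemma 5.1, the surjection $L\otimes V\to I$ preserves quadratic forms.

If the form is non-zero on $R$, then $p=2$, and adding vectors of $R$ makes a complement hyperbolic. Otherwise $R^\perp/R=A/R\perp I/R$ is Witt equivalent to $Q_M$, and Lemma 5.2 applies.

The second part is proved in the same way. Here $\beta(\mathcal P_M)\equiv s\pmod 8$, because the reductions of integral torsion classes form a totally singular subspace $T$ with $T^\perp/T\cong Y/2Y$. ∎

**§5B. Spin universal covers.** Both $A_u$ and $A'_u$ map onto $\mathbb F_2$, by reduction and by $(a,a')\mapsto a+a'$ respectively. A class $w\in H^2(G;\mathbb F_2)$ lifts to $A_u$ exactly when $Sq^1w+uw=0$. It lifts to $A'_u$ exactly when $uw=0$.

**Definition 5.4.** A pair $(\sigma,s)\in H_4(G;\mathbb Z)\times\mathbb Z$ is *admissible* if there is $w\in H^2(G;\mathbb F_2)$ such that:

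- $\langle y^2+wy,\sigma\rangle=0$ for all $y\in H^2(G;\mathbb F_2)$, and $\mathcal P_\sigma(w)\equiv s\pmod4$;
- $Q_\sigma(v)\equiv s\pmod8$ for every $u$ and every lift $v\in H^2(G;A_u)$ of $w$;
- $Q'_\sigma(v)=0$ for every $u$ and every lift $v\in H^2(G;A'_u)$ of $w$.

**Proposition 5.5.** *There is an even $M\in\mathcal M_4(G)$ with class $\sigma$ and signature $s$ if and only if $(\sigma,s)$ is admissible.*

*Proof.* We first show that, for any $N$ and any lift $v$ of $w_2=w_2(N)$ to the appropriate module,
$$\mathcal P_N(w_2)\equiv\operatorname{sign}N\ (\mathrm{mod}\ 4),\qquad Q_N(v)\equiv\operatorname{sign}N\ (\mathrm{mod}\ 8),\qquad Q'_N(v)=0.\tag2$$

The class $w_2$ is orthogonal to the reductions of torsion classes in $H^2(N;\mathbb Z_u)$, so it lifts to $\hat v\in H^2(N;\mathbb Z_u)$. Modulo torsion, $\hat v$ is characteristic in a unimodular lattice of signature $\operatorname{sign}N$. Hence $\hat v^2\equiv\operatorname{sign}N\pmod8$. Any other lift to $A_u$ changes $Q_N$ by $4(w_2y+y^2)=0$, for some mod $2$ class $y$. This proves the first two identities.

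For the third, let $\iota\colon\mathbb F_2\to A'_u$ be the diagonal. Then $\iota_*H^2(N;\mathbb F_2)$ is a Lagrangian for the polar form $B$ of $Q'_N$. On it we have
$$Q'_N(\iota_*y)=\langle y^2+Sq^1(uy),[N]\rangle=\langle w_2y,[N]\rangle=B(\iota_*y,v).$$
Thus $Q'_N+B(-,v)$ has Arf invariant zero, which means that $\operatorname{Arf}Q'_N=Q'_N(v)$. This Arf invariant is a bordism invariant over $B\mathbb Z/2$. It vanishes because $H_4(\mathbb Z/2;\mathbb Z)=0$ and $Q'$ is hyperbolic.

If $M$ is even, then $w_2(M)=c^*w$ for some $w$, and (2) proves admissibility.

Conversely, given $w$, choose a smooth $N\in\mathcal M_4(G)$ with class $\sigma$ and signature $s$. The class $w_2+c^*w$ is orthogonal to $c^*H^2(G;\mathbb F_2)$, so it is dual to some $x\in\pi$. Let $\kappa(x)\in H_1(G;\mathbb F_2)$ be the sum of the labels of its double points. Extend each $u$ to a ring homomorphism $\Lambda\to\mathbb Z$, and put
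$$f_x(u)=u(\lambda(x,x))=f_x(0)+4\langle u,\kappa(x)\rangle\in\mathbb Z/8.$$
We first arrange that $f_x=0$.

By Lemma 5.1 and (2), $f_x(0)$ is divisible by $4$. Define a linear functional on $\mathbb F_2\oplus H^1(G;\mathbb F_2)$ by
$$\ell(\alpha,u)=\alpha f_x(0)/4+\langle u,\kappa(x)\rangle.$$
If $\alpha Sq^1w+uw=0$, then $w$ has a lift $v$ to $A_u$ (for $\alpha=1$) or to $A'_u$ (for $\alpha=0$). Adding to $c^*v$ the spherical class defined by $x$ gives a lift of $w_2$. Lemma 5.1, admissibility and (2) then give $\ell(\alpha,u)=0$. Consequently
$$\ell(\alpha,u)=\langle\alpha Sq^1w+uw,z\rangle\quad\text{for some }z\in H_3(G;\mathbb F_2).$$

Build $BG$ from $N$ by attaching cells of dimension at least $3$. Lift a cycle representing $z$ to a chain over $\Lambda$, and let $y\in\pi$ be the attaching class of its new $3$-cells. For every $u$, the image of $y$ in $H_2(N;\mathbb Z_u)$ is $2y_u$, where $c_*y_u$ is the twisted Bockstein of $z$. Hence
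$$f_{x+y}(u)-f_x(u)=4(x\cdot y_u+y_u\cdot y_u)=4\langle c^*w,y_u\rangle=4\langle Sq^1w+uw,z\rangle=f_x(u).$$
So $f_{x+y}=0$. Replacing $x$ by $x+y$, we have $\kappa(x)=0$ and $h(x)^2\equiv0\pmod8$.

Now represent $x$ by a generically immersed sphere $\Sigma$, with regular neighbourhood $N_0\simeq S^2\vee\bigvee S^1$. The map $c|N_0$ factors up to homotopy through $\bigvee S^1\to B_1$, where $B_1$ is the $1$-skeleton of $BG$. Since $\kappa(x)=0$, we can alter the image of one circle by a relator so that the circles sum to zero in $H_1(B_1;\mathbb F_2)$.

Outside $N_0$, trivialize $w_2+c^*w$ so that the obstruction to extension is dual to $\Sigma$. Since $w$ vanishes on $B_1$, this gives $\partial N_0$ a spin structure. Its class in
$$\Omega_3^{\rm Spin}(\textstyle\bigvee S^1)=H_1(\bigvee S^1;\Omega_2^{\rm Spin})$$
is given by the Arf invariants of the linking tori at the double points. Each torus has the non-bounding structure on both meridians, so this class is the sum of the circles. Therefore $\partial N_0$ bounds a spin manifold $W$ over $B_1$.

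The manifold $M=(N\setminus\operatorname{int}N_0)\cup W$ has $w_2(M)=c^*w$. In bordism it differs from $N$ by $N_0\cup-W$, which maps to $B_1$ and contains $\Sigma$ as a characteristic surface. So $M$ represents $\sigma$ and has signature congruent to $s$ modulo $8$. Surgeries on circles, compatible with the trivialization, make $\pi_1(M)=G$. Adding $E_8$-manifolds corrects the signature. ∎

**§5C. Geography.** Given $(\sigma,\chi,s)$, put $e=\chi-\nu_\sigma(\mathbb F_2)$. Put $\gamma=s-\beta(\mathcal P_\sigma)\in\mathbb Z/8$ if $\mathcal P_\sigma$ vanishes on its radical, and $\gamma=0$ otherwise.

**Theorem 5.6.** *If some $M\in\mathcal M_4(G)$ has class $\sigma$, Euler characteristic $\chi$ and signature $s$, then the following hold.*

- **(a)** *$\chi\equiv s\pmod2$ and $\chi\ge2+|s|$.*
- **(b)** *$\nu_\sigma(V)\le\chi\dim V$ for all simple $V$.*
- **(c)** *If $V$ is orthogonal and equality holds in (b), then $Q_\sigma$ is non-zero on its radical or $[Q_\sigma]=s[V]$.*
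- **(d)** *Either $e\ge1$ and $(e,\gamma)\ne(1,\pm3),(2,4)$, or else $(\sigma,s)$ is admissible and $(e,\gamma)\ne(0,4)$.*

*Conversely, these conditions imply that $M$ exists, provided that (b) is strict for every wild module. In particular they are necessary and sufficient when $G$ is solvable.*

*Proof.* Necessity follows from $0\le\delta_V\le m_V=\chi\dim V-\nu_\sigma(V)$, Lemmas 3.4 and 5.3, and Proposition 5.5. The two alternatives in (d) correspond to $M$ odd and $M$ even.

Conversely, choose $M$ with class $\sigma$ and signature $s$. Take it odd in the first alternative of (d), and even in the second. Lemmas 3.4 and 5.3 give $\delta_{\mathbb F_2}\le e$.

For $V\ne\mathbb F_2$, use $(*)$ if (b) is strict. If equality holds, then $\delta_V$ is even. It vanishes by Lemma 3.3 outside the quadratic case, and by (c) and Lemma 5.3 in that case. Hence $\bar q(M)\le\chi$. Apply Theorem B, and add copies of $S^2\times S^2$ as needed. ∎

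*The proof of Theorem C.* Take $\chi=2$ and $s=0$ in Theorem 5.6. Conditions (b) and (c) are conditions 1 and 2. They force $\nu_\sigma(\mathbb F_p)=2$ for all $p$, so $e=0$. By Remark 2.3, any manifold of class $\sigma$ has $K\cong Y/2Y$, whence $\gamma=0$. Thus (d) is condition 3.

If $|G|$ is odd, then condition 3 holds with $w=0$. The only orthogonal modules are the trivial modules $\mathbb F_p$ with $p$ odd, since $G$ has no non-trivial self-dual absolutely simple modules. For a manifold of class $\sigma$ and signature $0$, Remark 2.3 shows that $I/R\cong Y/pY$ is hyperbolic. Lemma 5.3 then gives condition 2. ∎

## 6. Some examples and questions

**§6A. Abelian groups.**

*The proof of Theorem D.* Non-trivial simple modules have no cohomology, so we consider the modules $\mathbb F_p$ one at a time. Write the Sylow $p$-subgroup as $\langle g_1\rangle\times\dots\times\langle g_r\rangle$. Then $H^2(G;\mathbb F_p)$ has a basis consisting of reductions $y_i$ of integral classes, and products $x_ix_j$ for $i<j$, which we abbreviate to $ij$. We have
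$$\nu_\sigma(\mathbb F_p)=2+r(r-1)-\rho_\sigma(\mathbb F_p),\qquad \rho_\sigma(\mathbb F_p)\le\tbinom{r+1}2.$$
For $p=2$, the squares of the basis vectors are reductions of torsion classes. The pairing is thus alternating and has even rank. This proves the lower bound.

We use two kinds of class in $H_4(G;\mathbb Z)$.

- The class $[i|j]$ is given by a $3$-dimensional lens space for $g_i$ times a circle for $g_j$. It pairs $y_i$ with $ij$, and nothing else.
- The class $[ijlm]$ is given by a $4$-torus. It pairs $ij$ with $lm$, $il$ with $jm$, and $im$ with $jl$.

For a sum $\sigma$ of such classes, consider $Q_\sigma$, or $\mathcal P_\sigma$ if $p=2$. This form vanishes on each $y_i$, and on each $ij$ for which neither $[i|j]$ nor $[j|i]$ occurs. If such a vector pairs with exactly one other basis vector, we may *cancel* the two. The form is then the sum of a hyperbolic plane and its restriction to the remaining basis vectors.

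We can pass from rank $r$ to rank $r+4$ while changing the form only by hyperbolic planes. Call the new indices $a,b,c,d$. Group the old indices into pairs $\{i,i'\}$, leaving one index $0$ if $r$ is odd. Add
$$[a|b]+[c|d]+[abcd]+\sum_{\{i,i'\}}\big([abii']+[cdii']\big).$$
Also add $[b|c]+[d|a]$ if $r$ is even, and $[b|0]+[d|0]+[0abc]+[0acd]$ if $r$ is odd. Now cancel, in this order:

1. $y_a,y_b,y_c,y_d$ with their partners;
2. each $ai$ with $bi'$, and each $ci$ with $di'$;
3. if $r$ is odd, $a0$ with $bc$, and $c0$ with $ad$;
4. $ac$ with $bd$.

The old form remains.

For $r=0,1,2,3$, start with $0$, $0$, $[1|2]$ and $[1|2]+[2|3]+[3|1]$ respectively. For every $r$ we obtain a form which is hyperbolic apart from a radical of dimension at most one.

For odd $p$ and $r\ge5$ with $r\equiv1,2\pmod4$, we can instead obtain a non-singular form. It suffices to treat $r=5$ and $r=6$.

- For $r=5$, add the $[i|i+1]$, with $i\in\mathbb Z/5$, and all five tori. After cancelling the $y_i$, the matrix is a signed adjacency matrix of a pentagon, with determinant $\pm2$.
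- For $r=6$, use indices $a_i,b_i$ with $i\in\mathbb Z/3$. Add the $[a_i|a_{i+1}]$, the $[b_i|b_{i+1}]$ and the three tori $[a_ia_jb_ib_j]$. Cancellation leaves a signed triangle on the $a_ib_i$, again with determinant $\pm2$.

Let $\chi$ be the value asserted in the theorem. If $\chi$ is even, take the hyperbolic choice at every prime and $s=0$. The building blocks are spin with signature zero, so $(\sigma,0)$ is admissible by spin surgery and Proposition 5.5. Also $\gamma=0$.

If $\chi$ is odd, take $s=1$. Use the non-singular choice at the primes of rank $k$, and the hyperbolic choice elsewhere. The non-singular forms have odd dimension, so we can rescale those components of $\sigma$ to give the Witt class required by (c). Here $e$ is odd and $\gamma\in\{0,1\}$. In both cases Theorem 5.6 applies. ∎

*The proof of Example 1.2.* Let $m=\lfloor k/2\rfloor$ and choose independent generators $a_1,b_1,\dots,a_m,b_m$. Let $\sigma$ be the sum, over $n$-element sets $I$, of the $2n$-tori on $\{a_i,b_i:i\in I\}$. It lies in $R_{2n}(G)$ by Lemma 2.4.

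Consider the products of $n$ dual generators with distinct indices. They pair non-singularly, so $\rho_\sigma(\mathbb F_p)\ge2^n\binom mn$. This number, $\eta_n(\mathbb F_p)$ and $\dim H^n(G;\mathbb F_p)$ are all $k^n/n!+O(k^{n-1})$. Now apply Theorem A. ∎

**§6B. Two further examples.**

**Example 6.1 (The error term is needed).** Let $G=E\rtimes C$, where $E=\mathbb F_{25}^2$ and a generator $\zeta$ of $C=\mathbb F_{25}^\times$ acts by $\operatorname{diag}(\zeta,-\zeta^{-1})$. We claim that $\nu_2(G)=2$ and $q_4(G)=3$.

Over $\mathbb F_5$, the eigenvalues on $E$ are the powers of $\zeta$ with exponents $1,5,7,11$. On $\Lambda^2E$ the exponents are $6,8,16,18,12,12$. In characteristic $5$,
$$\eta_2(V)=\dim V^C+\dim\operatorname{Hom}_C(\Lambda^2E,V).$$
This is at most $1$, except for the sign character $V_0$, where it is $2$. In other characteristics $\eta_2(V)\le1$, because $C$ is cyclic.

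The space $H^2(G;V_0)$ consists of the alternating forms $\omega_a=\operatorname{Tr}(a\det)$ on $E$, for $a\in\mathbb F_{25}$. Each non-zero $\omega_a$ is non-singular, so $\omega_a\wedge\omega_a\ne0$. Thus $Q_\sigma$ is either zero or anisotropic of rank $2$, and the latter occurs for a $4$-torus in $BE$. Hence $\nu_2(G)=2$, but conditions 1 and 2 of Theorem C cannot both hold. Theorem A gives $q_4(G)=3$.

**Example 6.2.** For $S_4$ and the dihedral groups of order $4m$, the estimate in [AH, §6] is $2\le q_4\le4$. The value is $2$.

These groups have $\eta_2(\mathbb F_2)=2$, have $\eta_2(V)=0$ for non-trivial simple $V$, and have $H^2(G;\mathbb F_p)=0$ for odd $p$. Choose commuting involutions $g,g'$ whose lifts to a double cover do not commute, and a class $u\in H^1(G;\mathbb F_2)$ which is non-zero on $g$. For $S_4$ take $(12)$ and $(34)$. For a dihedral group take a reflection and the central rotation of order $2$.

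Let $\sigma$ be the class of the corresponding map $\mathbb{RP}^3\times S^1\to BG$. It pairs $u^2$ non-trivially with the class of the double cover, and $\langle u^4,\sigma\rangle=0$. So $\nu_\sigma(\mathbb F_2)=2$. Since $\mathbb{RP}^3\times S^1$ is spin with signature zero, $(\sigma,0)$ is admissible and Theorem C applies.

**§6C. Questions.** Three points are not settled here.

1. For $n$ odd, when is $q_{2n}(G)=0$ rather than $2$? The proof in Appendix A does not extend to this case.
2. What is $R_{2n}(G)$ when $n\ge3$ and $|G|$ has prime divisors $p\le n$?
3. Is there a cohomological formula for $\delta_V$ when $V$ is wild? Theorems A and B cover these modules, but Theorem 5.6 does not evaluate them.

Our four-dimensional constructions are topological. For general finitely presented groups, the smooth and topological invariants can differ [ME].

## Appendix A: The proof of Theorem 3.6

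We use three theorems about a connected semisimple group $\mathbf H$ over $\mathbb Q$.

- **Harder** [Ha, Satz 4.3.3]. A projective homogeneous $\mathbf H$-variety with points over $\mathbb R$ and over every $\mathbb Q_p$ has a rational point.
- **Kneser** [PR, Theorem 6.4]. If $\mathbf H$ is simply connected, then $H^1(\mathbb Q_p,\mathbf H)=1$.
- **Strong approximation** [PR, Theorem 7.12]. If $\mathbf H$ is simply connected and every $\mathbb Q$-simple factor has non-compact real points, then $\mathbf H(\mathbb Q)$ is dense in the group of finite adelic points.

**§A1. Rational points.** Put $d=\varepsilon\chi(M)-2$ and $s=\operatorname{sign}M$, so that $d\ge2+|s|$. Write $\mathbb QG=A_0\times\dots\times A_r$ as a product of simple algebras, with $A_0=\mathbb Q$ belonging to the trivial representation. Each factor is invariant under the involution.

Accordingly $L\otimes\mathbb Q=L^0\perp\dots\perp L^r$, with non-singular summands. Here $L^0=H_n(M;\mathbb Q)$. An Euler characteristic count gives $L^i\cong A_i^{d+2}$ for $i\ge1$.

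Let $X_i$ be the variety of $x\in L^i$ with $\lambda(x,x)=0$ and $\lambda(x,L^i)=A_i$. Let $\mathbf H_i$ be the simply connected cover of the derived group of the identity component of the isometry group of $L^i$. Put $X=\prod X_i$ and $\mathbf H=\prod\mathbf H_i$.

We claim that $X(\mathbb Q)\ne\emptyset$. The form $L^0$ is symplectic, or comes from an indefinite unimodular lattice, so it is isotropic.

The multisignature of $\widetilde M$ is $s$ times the regular representation [Wa, Proposition 13B.1]. For $n$ even and $i\ge1$, it follows that $L^i\otimes\mathbb R$ has free positive and negative parts of ranks $(d+2\pm s)/2\ge2$. For $n$ odd it is hyperbolic. Thus $X_i(\mathbb R)\ne\emptyset$, and $X_i(\mathbb Q_p)\ne\emptyset$ by hypothesis.

The totally isotropic free rank one summands of $L^i$ form a projective homogeneous $\mathbf H_i$-variety. Harder's theorem proves the claim. Fix $x_0\in X(\mathbb Q)$.

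**§A2. Local transitivity.** We show that $\mathbf H_i(\mathbb Q_p)$ is transitive on $X_i(\mathbb Q_p)$ for $i\ge1$. Let $k$ be the degree of an irreducible complex character belonging to $A_i$.

Over $\overline{\mathbb Q}$, the group $\mathbf H_i$ is a product of copies of $SL_{(d+2)k}$, $Sp_{(d+2)k}$ or $Spin_{(d+2)k}$. In the last two cases, a point of $X_i$ is an isotropic $k$-frame in each factor. In the first case, it is a $k$-frame together with an annihilating $k$-frame in the dual space.

So $X_i$ is homogeneous. Each stabilizer is an extension, by a unipotent group, of a product of copies of $SL_{dk}$, $Sp_{dk}$ or $Spin_{dk}$. Unless we obtain $Spin_2$, Kneser's theorem shows that its $H^1$ over $\mathbb Q_p$ is trivial. Transitivity follows.

The group $Spin_2$ occurs only when $n$ is even, $d=2$, and $A_i=\mathbb Q$ belongs to a character $u\colon G\to\pm1$. Then $L^i$ contains the unimodular lattice $H_n(M;\mathbb Z_u)/\text{torsion}$, of rank $4$ and signature $s=0$. Hence $L^i$ is hyperbolic. The torus $Spin_2$ is split, and Hilbert's Theorem 90 gives the same conclusion.

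For $n$ odd, the symplectic group $\mathbf H_0(\mathbb Q_p)$ is also transitive on $X_0(\mathbb Q_p)$.

**§A3. The trivial representation.** Put
$$U_p=\{x\in L_p:\mu(x)=0,\ \lambda(x,L_p)=\Lambda_p\}.$$
This set is non-empty by hypothesis. It is open in $X(\mathbb Q_p)$, since $\mu$ is continuous and takes only finitely many values on vectors with $\lambda(x,x)=0$. For $p$ odd, $\mu$ is determined by $\lambda$.

Choose a finite set $S$ of primes, containing the divisors of $2|G|$, such that $x_0\in U_p$ for $p\notin S$. For $p\in S$, choose $x_p\in U_p$ belonging to a hyperbolic pair. We want $x_p\in\mathbf H(\mathbb Q_p)x_0$.

By §A2, only the components $x_p^0,x_0^0\in L^0\otimes\mathbb Q_p$ for $n$ even need attention. In that case $\dim L^0=d$. We can arrange that
$$t_px_p^0\in\mathbf H_0(\mathbb Q_p)\,x_0^0\quad\text{for some }t_p\in\mathbb Q_p^\times.$$

If $d=2$, there are only two isotropic lines. After exchanging $x_p$ with its partner if necessary, $x_p^0$ and $x_0^0$ lie on the same line.

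If $d\ge3$, Witt's theorem gives a rotation taking $x_0^0$ to $x_p^0$. Let $t_p$ represent its spinor norm. Precompose it with the rotation of a hyperbolic plane which multiplies $x_0^0$ by $t_p$. The composite has trivial spinor norm, so it lifts to $\mathbf H_0(\mathbb Q_p)$.

Put $t=\prod_{p\in S}p^{v_p(t_p)}$. Replace $x_p$ by $(t_p/t)x_p$, which is still in $U_p$ because $t_p/t\in\mathbb Z_p^\times$. Replace $x_0^0$ by $x_0^0/t$, leaving the other components of $x_0$ alone. This multiplies $x_0$ by an element which is a unit of $\Lambda_p$ for every $p\notin S$, so still $x_0\in U_p$ for those primes. Now $x_p\in\mathbf H(\mathbb Q_p)x_0$ for all $p\in S$.

**§A4. Approximation.** Every $L^i$ is isotropic, so every $\mathbb Q$-simple factor of $\mathbf H$ is isotropic. This includes type $D_2$, where the spin group is $SL_2\times SL_2$ or a restriction of scalars of $SL_2$.

Strong approximation therefore gives $g\in\mathbf H(\mathbb Q)$ with $gx_0\in U_p$ for $p\in S$, and $gL_p=L_p$ for $p\notin S$. Then $x=gx_0$ lies in $U_p$ for every $p$. It follows that $x\in L$, $\mu(x)=0$ and $\lambda(x,L)=\Lambda$.

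Choose $y\in L$ with $\lambda(x,y)=1$. Then $x$ and $y-\varepsilon x\mu(y)$ form a hyperbolic pair. ∎

## References

[AH] A. Adem and I. Hambleton, *Minimal Euler characteristics for even-dimensional manifolds with finite fundamental group*, Forum Math. Sigma 11 (2023), e24.

[Br] E. H. Brown, *Generalizations of the Kervaire invariant*, Ann. of Math. 95 (1972).

[CF] R. Carter and P. Fong, *The Sylow 2-subgroups of the finite classical groups*, J. Algebra 1 (1964).

[FQ] M. Freedman and F. Quinn, *Topology of 4-manifolds*, Princeton, 1990.

[HO] A. Hahn and O. T. O'Meara, *The classical groups and K-theory*, Springer, 1989.

[HK1] I. Hambleton and M. Kreck, *On the classification of topological 4-manifolds with finite fundamental group*, Math. Ann. 280 (1988).

[HK2] I. Hambleton and M. Kreck, *Cancellation of hyperbolic forms and topological four-manifolds*, J. Reine Angew. Math. 443 (1993).

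[Ha] G. Harder, *Bericht über neuere Resultate der Galoiskohomologie halbeinfacher Gruppen*, Jahresber. Deutsch. Math.-Verein. 70 (1968).

[HW] J.-C. Hausmann and S. Weinberger, *Caractéristiques d'Euler et groupes fondamentaux des variétés de dimension 4*, Comment. Math. Helv. 60 (1985).

[KS] R. Kirby and L. Siebenmann, *Foundational essays on topological manifolds, smoothings, and triangulations*, Princeton, 1977.

[KL1] P. Kirk and C. Livingston, *The Hausmann–Weinberger 4-manifold invariant of abelian groups*, Proc. Amer. Math. Soc. 133 (2005).

[KL2] P. Kirk and C. Livingston, *The geography problem for 4-manifolds with specified fundamental group*, Trans. Amer. Math. Soc. 361 (2009).

[Kr] M. Kreck, *Surgery and duality*, Ann. of Math. 149 (1999).

[ME] M. Miller Eismeier, *The topological and smooth Hausmann–Weinberger invariants disagree*, arXiv:2601.07040.

[PR] V. Platonov and A. Rapinchuk, *Algebraic groups and number theory*, Academic Press, 1994.

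[PRT] M. Powell, A. Ray and P. Teichner, *The 4-dimensional disc embedding theorem and dual spheres*, arXiv:2006.05209.

[Sw] R. G. Swan, *Minimal resolutions for finite groups*, Topology 4 (1965).

[Te] P. Teichner, *On the signature of four-manifolds with universal covering spin*, Math. Ann. 295 (1993).

[Wa] C. T. C. Wall, *Surgery on compact manifolds*, 2nd ed., Amer. Math. Soc., 1999.

[Wo] J. A. Wood, *Witt's extension theorem for mod four valued quadratic forms*, Trans. Amer. Math. Soc. 336 (1993).
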